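\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}

\title{Local rigidity for symplectic billiards\\ that are integrable near the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $q_0$, a domain which is sufficiently $C^4$-close to an ellipse, and whose symplectic billiard map has an invariant curve of periodic orbits of rotation number $1/q$ for each $q\geq q_0$, is an ellipse. Tsodikovich proved this for $q_0=3$, under a $C^{127}$ bound. In higher regularity we allow arbitrary numerators, so that rational integrability on any interval of rotation numbers suffices. The low harmonics, which these curves do not detect to first order, are excluded by an $\ell$-adic argument.
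\end{abstract}

\section{Introduction and the main results}\label{sec:intro}

The symplectic billiard of Albers and Tabachnikov \cite{AT} is the system whose periodic orbits are the inscribed polygons of critical area in a convex domain. It is integrable in ellipses, and the analogue of the Birkhoff conjecture asks whether there are other examples. Baracco and Bernardi \cite{BB} showed that there are none if the whole phase space is foliated by invariant curves. For centrally symmetric domains, Baracco, Bernardi and Nardi \cite{BBN} need the foliation only between the boundary and a curve of $4$-periodic orbits.

The closest result to ours is due to Tsodikovich \cite{T}, who adapted the method of Avila, De Simoi and Kaloshin \cite{ADK}. He proved that a $C^1$-small, $C^{127}$-bounded perturbation of an ellipse is an ellipse, provided that it has a periodic invariant curve (Definition \ref{def:periodic}) of rotation number $1/q$ for \emph{every} $q\geq3$.

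In this work we discard any finite number of these curves, so that the assumption concerns only an arbitrarily thin neighborhood of the boundary. We measure the distance from ellipses by the affine curvature $\kappa$, as a function of affine arc-length, after scaling the affine perimeter to $2\pi$. Ellipses are the domains with $\kappa\equiv1$.

\begin{theorem}\label{thm:main}
For every integer $q_0\geq3$ there is $\varepsilon>0$ with the following property. Let $\Omega$ be a bounded convex domain with $C^4$ boundary of positive curvature, such that $\norm{\kappa-1}_{L^2}<\varepsilon$. If the symplectic billiard map in $\Omega$ has a periodic invariant curve of rotation number $1/q$ for every $q\geq q_0$, then $\Omega$ is an ellipse.
\end{theorem}

With more derivatives, the curves may lie anywhere in the phase space, and a set of periods of density zero is enough.

\begin{theorem}\label{thm:any}
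For every integer $q_0\geq3$ there are an integer $r$ and $\varepsilon>0$ with the following property. Let $\Omega$ be a bounded convex domain with $C^{r+4}$ boundary of positive curvature, such that $\norm{\kappa-1}_{C^r}<\varepsilon$. Suppose that for every $q\geq q_0$ which is prime or at most $r$, there is a periodic invariant curve whose rotation number has denominator $q$ in lowest terms. Then $\Omega$ is an ellipse.
\end{theorem}

\begin{remark}
A domain which is $C^4$-close to an ellipse has $\kappa-1$ uniformly small. By interpolation, the case $q_0=3$ of Theorem \ref{thm:main} therefore contains the theorem of \cite{T}, with $5$ in place of $127$.

A nonempty open interval $I\subset(0,\frac12)$ contains reduced fractions with every large denominator. Hence, by Theorem \ref{thm:any}, a domain close enough to an ellipse (in a sense depending on $I$) which has periodic invariant curves for all rational numbers in $I$ is an ellipse.

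Both theorems are local. We do not prove the conjecture for domains far from ellipses, and the constants $\varepsilon$ and $r$, which come from a compactness argument, depend on $q_0$.
\end{remark}

For Birkhoff billiards, the local results \cite{ADK,KS} were extended to integrability near the boundary by Huang, Kaloshin and Sorrentino \cite{HKS} and by Koval \cite{K}, and to an arbitrary interval of rotation numbers by Huang \cite{H}. These three works linearize at an ellipse which is not a circle, where different harmonics are coupled, and they use numerators other than $1$. It is pointed out in \cite{T} that this route is closed for symplectic billiards, since every ellipse is affinely a circle. Indeed, the linearization of Theorem \ref{thm:main} is false for $q_0>3$: the harmonics of orders $3,\dots,q_0-1$ preserve all the assumed curves to first order. The recent preprints \cite{O1,O2} treat Birkhoff billiards with no closeness assumption, but they require a full foliation near the boundary.

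The relation between a curve of $q$-periodic orbits and the $q$-th Fourier coefficient goes back to \cite{RR,ADK}. For Birkhoff billiards, the fact that the curves of rotation number $1/q$ determine the high harmonics appears infinitesimally in \cite{HK} and nonlinearly in \cite[Section 2]{O2}. Subsections \ref{sub:polygons} and \ref{sub:fourier} follow the scheme of the latter, with different estimates that work in low regularity. The main new ingredient is the arithmetic treatment of the low harmonics. The device of moving a problem over $\C$ to an $\ell$-adic field is borrowed from the proof of the Skolem--Mahler--Lech theorem \cite{L,C}.

\textbf{Structure of the paper:} Section \ref{sec:bg} contains the definitions and describes the billiard in terms of the affine curvature. The two theorems are proved together in Section \ref{sec:proof}, which opens with an outline.

\section{Background}\label{sec:bg}

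\subsection{Symplectic billiards}

Let $\omega$ be the area form of the plane, and let $\gamma$ be a positively oriented $2\pi$-periodic parametrization of $\partial\Omega$. Denote by $t^*$ the first parameter after $t$ at which the tangent is parallel to $\gamma'(t)$. The phase cylinder consists of the pairs $(t_0,t_1)$ with $t_0<t_1<t_0^*$, modulo a common shift by $2\pi$. An orbit is a sequence with $t_j<t_{j+1}<t_j^*$ and
\begin{equation}\label{eq:law}
\omega\big(\gamma'(t_j),\gamma(t_{j+1})-\gamma(t_{j-1})\big)=0,
\end{equation}
see \cite{AT}. We call it a \emph{$(p,q)$-orbit} if $t_{j+q}=t_j+2\pi p$ for all $j$. Here $0<p/q<\frac12$, and $p,q$ need not be coprime.

\subsection{Affine arc-length and the generating function}

After a homothety, we may choose $\gamma$ to be $2\pi$-periodic with $\omega(\gamma',\gamma'')=1$. If the boundary is $C^4$, then this $\gamma$ is $C^3$, and
\begin{equation}\label{eq:ode}
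\gamma'''+(1+k)\gamma'=0,
\end{equation}
where the continuous function $\kappa=1+k$ is the affine curvature.

We will need to truncate $k$, so we define the billiard for any continuous $2\pi$-periodic function $k$. Take a solution of \eqref{eq:ode} with $\omega(\gamma',\gamma'')=1$, closed or not, and put
\begin{gather*}
S_k(x,y)=\omega(\gamma'(x),\gamma'(y)),\qquad
P_k(x,y)=\omega(\gamma'(x),\gamma(y)-\gamma(x)),\\
L_k(x,y)=\int_x^y\!\!\int_u^y S_k(u,u')\,du'\,du .
\end{gather*}
These functions depend only on $k$, and are invariant under a common shift of $x,y$ by $2\pi$. The function $L_k$ is twice the area between a chord and its arc. Since
\[
\partial_xL_k(x,y)=-P_k(x,y),\qquad \partial_yL_k(x,y)=P_k(y,x),
\]
equation \eqref{eq:law} says that $\sum_j L_k(t_j,t_{j+1})$ is stationary. For $k=0$ and $\theta=y-x$ we have $S_0=\sin\theta$, $P_0=1-\cos\theta$ and $L_0=\theta-\sin\theta$.

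By variation of constants, the derivative of $S_k(x,y)$ with respect to $k$ in a direction $v$ is $-\int_x^yS_k(x,u)v(u)S_k(u,y)\,du$. Integrating twice gives
\begin{equation}\label{eq:variation}
\frac{d}{ds}\Big|_{s=0}L_{k+sv}(x,y)=-\int_x^yv(u)P_k(u,x)P_k(u,y)\,du .
\end{equation}

\subsection{Periodic invariant curves}

\begin{definition}\label{def:periodic}
Let $p/q$ be in lowest terms. A \emph{periodic invariant curve} of rotation number $p/q$ is a non-contractible closed invariant curve in the phase cylinder, each point of which generates a $(p,q)$-orbit.
\end{definition}

We use only one consequence of this definition: for every $x\in\R$ there is a $(p,q)$-orbit with $t_0=x$.

\subsection{Norms and notation}

For a $2\pi$-periodic function $k$ we write
\[
\hat k_n=\frac1{2\pi}\int_0^{2\pi}k(t)e^{-\ii nt}dt,\qquad
\norm{k}^2=\norm{k}_{L^2}^2=\sum_n|\hat k_n|^2 .
\]
We split $k=k_{<N}+k_{\geq N}$, where $k_{<N}$ contains the harmonics with $|n|<N$. The $C^r$ norm is the sum of the maxima of the moduli of the derivatives of order at most $r$. The letter $C$ denotes absolute constants.

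\section{Proof of Theorems \ref{thm:main} and \ref{thm:any}}\label{sec:proof}

The proof has four steps.
\begin{enumerate}
\item We turn each invariant curve into an equation $F_q(k)=0$, where $F_q(k)$ is close to $\hat k_q$ (Lemma \ref{lem:fourier}).
\item Given a sequence of counterexamples tending to an ellipse, we translate the parameter far in the imaginary direction. The limit is a nontrivial formal perturbation of the hyperbola $xy=1$, with a family of periodic orbits of every large period (Lemma \ref{lem:limit}).
\item For a suitable prime $\ell$, the coefficients of this formal curve are $\ell$-adic integers (Lemma \ref{lem:fintegral}). Since the area is constant along a family of periodic orbits, the same holds for its invariant curves of period $d\ell$, where $d\neq4$ (Lemma \ref{lem:gintegral}).
\item A root of unity of order $d\ell$ has order $d$ in the residue field. This recovers, as congruences, enough of the missing conditions for small periods to give a contradiction (Subsection \ref{sub:finish}).
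\end{enumerate}

\subsection{Critical polygons and their action}\label{sub:polygons}

In this subsection $k$ is either a real continuous function, or a complex trigonometric polynomial. In the complex case the arguments of $S_k,P_k,L_k$ lie in the strip $|\operatorname{Im}t|\leq1$, integrals are taken along segments, and $\norm{k}$ is to be read as the supremum of $|k|$ in the strip.

Let $\norm k\leq1$ and $|y-x|\leq2\pi$. We have $\partial_yP_k=S_k$ and
\[
S_k(x,y)=\sin(y-x)-\int_x^y\sin(y-u)k(u)S_k(x,u)\,du,
\]
so Gronwall's inequality gives
\begin{equation}\label{eq:Pbounds}
\begin{aligned}
|\partial_y^jP_k(x,y)|&\leq C|y-x|^{2-j},&&j=0,1,2,\\
|\partial_y^j(P_k-P_0)(x,y)|&\leq C\norm k\,|y-x|^{3-j},&&j=0,1.
\end{aligned}
\end{equation}
Put $R=L_k-L_0$. By \eqref{eq:variation},
\begin{equation}\label{eq:R}
R(x,y)=-\int_0^1\!\!\int_x^yk(u)P_{sk}(u,x)P_{sk}(u,y)\,du\,ds .
\end{equation}
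Both $P_{sk}$ and $S_{sk}$ vanish on the diagonal, so we can differentiate twice without boundary terms. Thus the partial derivatives of order $j=1,2$ satisfy
\begin{equation}\label{eq:Rbounds}
|\partial^jR(x,y)|\leq C|y-x|^{4-j}\int_x^y|k(u)|\,|du| .
\end{equation}

Fix integers $p\geq1$ and $q>2p$. Put $h=2\pi p/q$, and let $\Lambda=1$ if $p=1$ and $\Lambda=q^4$ otherwise. Since $\sin h\geq2/q$, in both cases
\begin{equation}\label{eq:Lambda}
p\leq\Lambda,\qquad h^3pq\leq C\Lambda\sin^2h,\qquad h^2pq\leq C\Lambda\sin h .
\end{equation}
On the space of vectors $w=(w_0,\dots,w_q)$ with $w_0=w_q=0$, define
\[
\langle w,\tilde w\rangle=q\sum_{j=0}^{q-1}(w_{j+1}-w_j)(\tilde w_{j+1}-\tilde w_j),\qquad |w|=\langle w,\bar w\rangle^{1/2}.
\]
Then $\max_j|w_j|\leq|w|$. For $x\in\R$ put
\[
\cA(w)=\sum_{j=0}^{q-1}L_k(t_j,t_{j+1}),\qquad t_j=x+jh+w_j .
\]
Its partial derivatives at $w=0$ are $G(x+jh)$, where
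\[
G(y)=\partial_2R(y-h,y)+\partial_1R(y,y+h).
\]
We denote their partial sums by $\Sigma_J(x)=\sum_{j=1}^JG(x+jh)$.

\begin{lemma}\label{lem:chain}
There are absolute constants $\eta,c\in(0,1)$ such that if $\Lambda\norm k\leq c$, then $\cA$ has a unique critical point $w=w(x)$ in the ball $|w|\leq\eta\sin h$. It is non-degenerate, and
\begin{equation}\label{eq:wbound}
|w(x)|\leq\frac{2q}{\sin h}\Big(\frac1q\sum_{J=1}^{q-1}|\Sigma_J(x)|^2\Big)^{1/2}\leq C\Lambda\norm k\sin h .
\end{equation}
\end{lemma}

\begin{proof}
In the ball we have $|t_{j+1}-t_j-h|\leq\eta\sin h$, and the integrals of $|k|$ over the segments $[t_j,t_{j+1}]$ add up to at most $Cp\norm k$. By \eqref{eq:Rbounds},
\[
\cA''(w)(u,\tilde u)=\sum_j\sin(t_{j+1}-t_j)(u_{j+1}-u_j)(\tilde u_{j+1}-\tilde u_j)+O\big(h^2p\norm k\,|u||\tilde u|\big).
\]
By \eqref{eq:Lambda}, the form $\frac q{\sin h}\cA''(w)$ differs from $\langle\cdot,\cdot\rangle$ by at most $C(\eta+c)$ in norm. For small $\eta$ and $c$, the map $w\mapsto w-\frac q{\sin h}\nabla\cA(w)$ is therefore $\frac12$-Lipschitz in the ball, the gradient being taken with respect to $\langle\cdot,\cdot\rangle$.

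Summation by parts gives $\cA'(0)u=-\sum_J\Sigma_J(x)(u_{J+1}-u_J)$. Hence
\[
|\nabla\cA(0)|\leq\Big(\frac1q\sum_J|\Sigma_J(x)|^2\Big)^{1/2}\leq Ch^3p\norm k .
\]
By \eqref{eq:Lambda}, our map preserves the ball if $c$ is small compared to $\eta$. Its fixed point satisfies \eqref{eq:wbound}.
\end{proof}

Denote the critical value by $W_k(x)$. By the implicit function theorem, $w$ and $W_k$ are $C^1$ in $x$ and along segments of functions $k$. In the complex case they are holomorphic in the coefficients of $k$. By uniqueness and stationarity,
\begin{equation}\label{eq:Wprime}
W_{k(\cdot+y)}(x)=W_k(x+y),\qquad W_k'(x)=P_k(t_q,t_{q-1})-P_k(t_0,t_1)
\end{equation}
for real $x,y$. In particular $W_k$ is $2\pi$-periodic.

\begin{lemma}\label{lem:constant}
After decreasing $c$, the following holds. Suppose that $k$ comes from a domain $\Omega$, that $\Lambda\norm k\leq c$, and that a $(p,q)$-orbit starts at every point of $\partial\Omega$. Then $W_k$ is constant.
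\end{lemma}

\begin{proof}
It is enough to show that every $(p,q)$-orbit lies in the ball of Lemma \ref{lem:chain}, with $x=t_0$. The orbit is then the critical point, and \eqref{eq:law} at $t_0$ gives $W_k'(x)=0$.

Let $\theta_j=t_{j+1}-t_j$ and $\theta=\max\theta_j$. Since $t^*$ is the first zero of $S_k(t,\cdot)$ after $t$, \eqref{eq:Pbounds} gives $\theta\leq\pi+C\norm k\leq\frac32\pi$. By stationarity and \eqref{eq:Rbounds},
\[
|\cos\theta_j-\cos\theta_{j-1}|\leq C\theta^3\int_{t_{j-1}}^{t_{j+1}}|k| .
\]
So any two of the numbers $\cos\theta_j$ differ by at most $\tau=C\theta^3p\norm k$. As $\min\theta_j\leq h$, we get
\[
\theta^2/C\leq1-\cos\theta\leq1-\cos h+\tau .
\]
Since $p\norm k\leq c$, it follows that $\theta\leq Ch$. Then $\tau\leq Ccq^{-1}\sin^2h$ by \eqref{eq:Lambda}.

If $\theta\geq\pi$, then $\frac12\sin^2h\leq1+\cos h\leq\tau+C\norm k^2\leq C\tau$, which is false for small $c$. So all $\theta_j$ lie in $(0,\pi)$. Their mean is $h$, and thus $|\cos\theta_j-\cos h|\leq\tau$. The sine is at least $\frac12\sin h$ within distance $\frac12\sin h$ of $h$, so $|\theta_j-h|\leq2\tau/\sin h$. Therefore $|w|\leq2q\tau/\sin h\leq Cc\sin h\leq\eta\sin h$.
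\end{proof}

\subsection{Fourier estimates for the affine curvature}\label{sub:fourier}

From now on $\norm\cdot$ is always the $L^2$ norm. With $p$ understood, define
\[
F_q(k)=\frac1{2\pi M}\int_0^{2\pi}W_k(x)e^{-\ii qx}dx,\qquad M=\frac{6q\sin h}{(q^2-1)(q^2-4)}\geq q^{-4}.
\]
Then $F_q(0)=0$, and $F_q(k)=0$ in the situation of Lemma \ref{lem:constant}.

\begin{lemma}\label{lem:fourier}
Let $k,\tilde k$ be real, of norm at most $c/\Lambda$. Put $v=k-\tilde k$ and $E_q=F_q(k)-F_q(\tilde k)-\hat v_q$. Then $|W_k-W_{\tilde k}|\leq Cq\norm v$, and
\begin{equation}\label{eq:crude}
|E_q|\leq Cq^9(\norm k+\norm{\tilde k})\norm v .
\end{equation}
If we take $p=1$ for every $q$, then
\begin{equation}\label{eq:sharp}
\Big(\sum_{q\geq3}|E_q|^2\Big)^{1/2}\leq C(\norm k+\norm{\tilde k})\norm v .
\end{equation}
\end{lemma}

\begin{proof}
Let $k^s=\tilde k+sv$, and let $w^s$ be the corresponding critical point. By stationarity and \eqref{eq:variation},
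\[
\frac d{ds}W_{k^s}(x)=-\sum_j\int_{t_j}^{t_{j+1}}v(u)P_{k^s}(u,t_j)P_{k^s}(u,t_{j+1})\,du .
\]
This proves the bound on $W_k-W_{\tilde k}$.

Let $\beta$ be the $h$-periodic function given on $[0,h]$ by
\[
\beta(u)=(1-\cos u)(1-\cos(h-u))=\big(\cos(u-\tfrac h2)-\cos\tfrac h2\big)^2 .
\]
By \eqref{eq:Pbounds}, replacing $P_{k^s}$ by $P_0$ changes the kernel above by $O(h^5\norm{k^s})$. The resulting kernel is $\beta(u-x)+O(h^3|w^s|)$. This follows from the mean value theorem if $u-x\in[jh,(j+1)h]$, and otherwise both are $O(h^2|w^s|^2)$. Hence
\begin{equation}\label{eq:dW}
\frac d{ds}W_{k^s}(x)=-\int_0^{2\pi p}v(x+u)\beta(u)\,du+O\Big(p\norm v\big(h^3|w^s(x)|+h^5\norm{k^s}\big)\Big).
\end{equation}
Since $e^{\ii qh}=1$, for $j=0,1,2$ we have
\[
\int_0^h\cos\big(j(u-\tfrac h2)\big)e^{\ii qu}du=-\frac{2j\sin(jh/2)}{q^2-j^2}.
\]
So the $q$-th Fourier coefficient of the main term of \eqref{eq:dW} is
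\[
-q\hat v_q\int_0^h\beta(u)e^{\ii qu}du=-q\hat v_q\Big(\frac{2\sin h}{q^2-1}-\frac{2\sin h}{q^2-4}\Big)=M\hat v_q .
\]
Integrating in $s$ and using \eqref{eq:wbound}, we obtain \eqref{eq:crude}.

For $p=1$, let $\Delta_q(k)$ be the $L^2$ norm of $x\mapsto q|w(x)|$. Then \eqref{eq:dW} gives
\[
|E_q|\leq C\norm v\int_0^1\big(\Delta_q(k^s)+q^{-1}\norm{k^s}\big)ds,
\]
and \eqref{eq:sharp} follows from Minkowski's inequality and the next lemma.
\end{proof}

\begin{lemma}\label{lem:displacement}
If $k$ is real and $\norm k\leq c$, then $\sum_{q\geq3}\Delta_q(k)^2\leq C\norm k^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:wbound}, $\Delta_q(k)\leq Cq^3\max_J\norm{\Sigma_J}$. By \eqref{eq:R} and \eqref{eq:Pbounds},
\[
G(y)=\int_{-h}^hk(y+u)\psi(u)\,du+O\Big(h^4\norm k\int_{y-h}^{y+h}|k|\Big),
\]
where $\psi(u)=\sin u\,(1-\cos(h-|u|))$. The error contributes $O(q^{-4}\norm k^2)$ to $\Sigma_J$. The function $\psi$ is odd, vanishes at $\pm h$, and satisfies $|\psi'|\leq Ch^2$. So its integral is zero, and for $n\neq0$,
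\[
\Big|\int_{-h}^h\psi(u)e^{\ii nu}du\Big|\leq\frac C{q^4}\min\Big\{\frac{|n|}q,\frac q{|n|}\Big\}.
\]
Also $|\sum_{j=1}^Je^{\ii njh}|\leq Cq/(1+\dist(n,q\Z))$ for $J<q$. By Parseval's identity,
\[
\Delta_q(k)^2\leq\frac{C\norm k^4}{q^2}+C\sum_{n\geq1}|\hat k_n|^2\mu_{n,q},\qquad
\mu_{n,q}=\Big(\frac{\min\{n/q,q/n\}}{1+\dist(n,q\Z)}\Big)^2 .
\]
It remains to bound $\sum_q\mu_{n,q}$ uniformly in $n$. Group the values of $q$ according to the integer $l$ nearest to $n/q$. For $l=0$ we have $\mu_{n,q}\leq q^{-2}$. For $l\geq1$ we have $q/n\leq2/l$, so the group contributes at most $4l^{-2}\sum_q(1+|n-lq|)^{-2}\leq Cl^{-2}$. Both bounds are summable.
\end{proof}

The next lemma says that low harmonics contribute to $F_q$ only at high order.

\begin{lemma}\label{lem:polynomial}
For every $N$ there is $\rho_N\in(0,c]$, independent of $p,q$, such that $W_k(x)$ and $F_q(k)$ are holomorphic in $k=\sum_{|j|<N}\hat k_je^{\ii jt}$ on the polydisc $|\hat k_j|\leq\rho_N/\Lambda$. If $k$ lies in this polydisc and $|\hat k_j|\leq B\delta^j$ for $0<j<N$, where $B\geq1$ and $\delta>0$, then
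\[
|F_q(k)|\leq Cq^5(B\Lambda\delta/\rho_N)^q .
\]
\end{lemma}

\begin{proof}
Choose $\rho_N$ so small that the complex case of Lemma \ref{lem:chain} applies near the polydisc. There $|W_k|\leq Cq$, so $|F_q|\leq Cq^5$. We may thus assume that $Z=\rho_N/(B\Lambda\delta)>1$. For $1\leq|z|\leq Z$, the polynomial with coefficients $\hat k_jz^j$ stays in the polydisc. By \eqref{eq:Wprime}, the value of $F_q$ on it is $z^qF_q(k)$ when $|z|=1$, and hence for all these $z$. Now take $z=Z$.
\end{proof}

The three lowest harmonics are controlled by the fact that the boundary is a closed curve.

\begin{lemma}\label{lem:closing}
If $k$ comes from a domain and $\norm k\leq1$, then $|\hat k_j|\leq C\norm k^2$ for $|j|\leq2$.
\end{lemma}

\begin{proof}
Identify the plane with $\C$ so that $\gamma'(0)=1$ and $\gamma''(0)=\ii$. By Gronwall's inequality, $\gamma'(t)=e^{\ii t}+O(\norm k)$. Since $\gamma$ is periodic, the Fourier coefficients of $k\gamma'=-\gamma'''-\gamma'$ of orders $0,\pm1$ vanish. This proves the bound for $j=0,-1,-2$, and $k$ is real.
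\end{proof}

\subsection{Rescaling argument}\label{sub:rescaling}

In suitable complex coordinates an ellipse is the hyperbola $xy=1$, and its orbits are the geometric progressions $x_j=\zeta^jx$. Our limit objects are perturbations of this picture near $x=0$.

\begin{definition}\label{def:formal}
A \emph{formal hyperbola} is a series
\[
f(x)=x^{-1}\Big(1+\sum_{n\geq3}a_nx^n\Big),\qquad a_n\in\C .
\]
A root of unity $\zeta\neq\pm1$ is \emph{periodic} for $f$ if there is $X=z+O(z^2)\in\C[[z]]$ such that, with $Y=f(X)$,
\begin{equation}\label{eq:formal}
X'(z)\big(Y(\zeta z)-Y(\zeta^{-1}z)\big)=Y'(z)\big(X(\zeta z)-X(\zeta^{-1}z)\big).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:limit}
Suppose that Theorem \ref{thm:main} or Theorem \ref{thm:any} fails for some $q_0\geq4$. Then there is a formal hyperbola $f\neq x^{-1}$ which has, for every $q\geq q_0$, a periodic root of unity of order exactly $q$.
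\end{lemma}

\begin{proof}
Take a sequence of counterexamples $\Omega_\nu$ with $\varepsilon=1/\nu$, and with $r=\nu$ in the case of Theorem \ref{thm:any}. We drop the index $\nu$. Thus $k\neq0$ and $\norm k\to0$. The symbols $O$ and $o$ refer to $\nu\to\infty$, except when applied to powers of $z$.

In the case of Theorem \ref{thm:main}, take $p=1$ for every $q$, and put $Q=\infty$.

In the case of Theorem \ref{thm:any}, put $Q=\norm k^{-1/(20q_0)}$. Every $q\geq q_0$ has a divisor $q'\geq q_0$ which is prime or at most $q_0^2$. So for $\nu\geq q_0^2$ and every $q\geq q_0$, we can choose $p$ such that a $(p,q)$-orbit starts at every point, with $p$ coprime to $q$ when $q\leq\nu$. Along a diagonal subsequence, $p$ is eventually constant for each $q$.

In both cases $\Lambda\norm k\to0$ uniformly for $q\leq Q$. By Lemma \ref{lem:constant}, for large $\nu$ we have $F_q(k)=0$ for all $q_0\leq q\leq Q$.

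\medskip\noindent\emph{Step 1: the size of the harmonics.}
Fix $N\geq q_0$, and let $\tilde k$ be either $0$ or $k_{<N}$. For $N\leq q\leq Q$ we have $\hat k_q=-F_q(\tilde k)-E_q$. Therefore
\begin{equation}\label{eq:tail}
\norm{k_{\geq N}}\leq\Big(2\sum_{N\leq q\leq Q}|F_q(\tilde k)|^2\Big)^{1/2}+o(\norm{k-\tilde k})+O(\norm k^N).
\end{equation}
In the first case this follows from \eqref{eq:sharp}. In the second case we use \eqref{eq:crude} and $Q^{10}\norm k\to0$ for $q\leq Q$. The harmonics above $Q$ have total norm at most $Q^{-20q_0N}\norm k_{C^{20q_0N}}\leq\norm k^N$, once $\nu\geq20q_0N$.

With $\tilde k=0$, \eqref{eq:tail} gives $\norm{k_{\geq q_0}}=o(\norm k)$. Together with Lemma \ref{lem:closing}, this shows that $\norm k=O(\max_{3\leq j<q_0}|\hat k_j|)$. Define
\[
\delta=\max_{3\leq j<q_0}|\hat k_j|^{1/j}.
\]
Then $0<\delta\leq\norm k^{1/q_0}$, $\norm k=O(\delta^3)$, and $\hat k_1,\hat k_2=O(\delta^6)$. For $q\leq Q$ we also have $\Lambda\leq\min\{q^4,\delta^{-1/5}\}$. We claim that
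\begin{equation}\label{eq:scales}
\norm{k_{\geq N}}=O(\delta^N)\qquad\text{for every }N\geq q_0 .
\end{equation}
By induction we may assume that $\hat k_j=O(\delta^j)$ for $0<j<N$. Lemma \ref{lem:polynomial} gives $|F_q(k_{<N})|\leq Cq^5(B_N\Lambda\delta)^q$, with $B_N$ independent of $q$ and $\nu$. Using $\Lambda\leq q^4$ for $q\leq2N$ and $\Lambda\delta\leq\delta^{4/5}$ for $q>2N$, we see that the first term on the right of \eqref{eq:tail}, with $\tilde k=k_{<N}$, is $O(\delta^N)$. The second term is absorbed by the left side. This proves \eqref{eq:scales}.

Along a further diagonal subsequence, the limits $\alpha_j=\lim\hat k_j\delta^{-j}$ exist for all $j\geq1$. We have $\alpha_1=\alpha_2=0$, and $|\alpha_j|=1$ for some $3\leq j<q_0$.

\medskip\noindent\emph{Step 2: the limit curve.}
Let $D=z\frac d{dz}$. In the variable $z=\delta e^{\ii t}$, the formal limit of \eqref{eq:ode} is
\begin{equation}\label{eq:limitode}
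D^3\Gamma=\Big(1+\sum_{j\geq3}\alpha_jz^j\Big)D\Gamma .
\end{equation}
For the coefficients of $\Gamma$ this reads $(n^3-n)\Gamma_n=\sum_{j\geq3}\alpha_j(n-j)\Gamma_{n-j}$. So there are unique formal solutions $\Gamma_+=z(1+O(z^3))$ and $\Gamma_-=z^{-1}(1+O(z^3))$. Put $\Gamma=(\Gamma_+,\Gamma_-)$, and define a formal hyperbola by $\Gamma_-=f(\Gamma_+)$.

The Wronskian $\omega(D\Gamma,D^2\Gamma)$ is constant, equal to $2$. If $f=x^{-1}$, it also equals $2(D\Gamma_+/\Gamma_+)^3$. Then $\Gamma_+=z$, and all $\alpha_j$ vanish by \eqref{eq:limitode}. Hence $f\neq x^{-1}$.

\medskip\noindent\emph{Step 3: the periodic orbits.}
Fix $q\geq q_0$ with the eventual value of $p$, and let $\zeta=e^{\ii h}$. This root of unity has order $q$. For $j\in\Z/q\Z$ put
\[
z_j=\zeta^jze^{\ii w_j},\qquad \Phi_j(z,w)=\omega\big(D\Gamma(z_j),\Gamma(z_{j+1})-\Gamma(z_{j-1})\big),
\]
where $w_0=0$. Each $\Phi_j$ is a formal power series in $z,w$, and modulo $z^N$ it depends only on the $\alpha_n$ with $n<N$. Moreover,
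\[
\Phi_j(0,w)=2\cos(h+w_{j+1}-w_j)-2\cos(h+w_j-w_{j-1}).
\]
Since $\sin h\neq0$, the equations $\Phi_1=\dots=\Phi_{q-1}=0$ have invertible linear part in $w$. They therefore have a unique formal solution $w(z)$ with $w(0)=0$. We claim that also $\Phi_0(z,w(z))=0$.

Fix $N\geq q_0$. Let $\phi_\nu(z)$ and $\phi(z)$ be the critical values $W(0)$ for the trigonometric polynomials
\[
\sum_{|j|<N}\hat k_j(z/\delta)^je^{\ii jt}\qquad\text{and}\qquad k_z(t)=\sum_{0<j<N}\alpha_jz^je^{\ii jt},
\]
respectively. By Lemma \ref{lem:polynomial}, there is $\rho>0$ such that $\phi_\nu$ is holomorphic for $\delta\leq|z|\leq\rho$ when $\nu$ is large, $\phi$ is holomorphic for $|z|\leq\rho$, and $\phi_\nu\to\phi$ uniformly on $|z|=\rho$. On the inner circle, Lemma \ref{lem:fourier} and \eqref{eq:scales} give
\[
\phi_\nu(\delta e^{\ii x})=W_{k_{<N}}(x)=W_k(x)+O(\delta^N),
\]
and $W_k$ is constant. So for $0<n<N$, the $n$-th Laurent coefficient of $\phi_\nu$ is $O(\delta^{N-n})$. In the limit, $\phi(z)=\phi(0)+O(z^N)$.

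Now let $\Gamma^N$ and $\Phi_j^N$ be defined like $\Gamma$ and $\Phi_j$, with $\alpha_n$ replaced by zero for $n\geq N$. The series $\Gamma^N$ converges, as $z=0$ is a regular singular point of its equation. The curve $t\mapsto\Gamma^N(ze^{\ii t})$ solves \eqref{eq:ode} for $k_z$, with Wronskian $-2\ii$, so
\[
P_{k_z}(t,t')=-\tfrac12\,\omega\big(D\Gamma^N(ze^{\ii t}),\Gamma^N(ze^{\ii t'})-\Gamma^N(ze^{\ii t})\big).
\]
Thus the critical point for $k_z$ and $x=0$ solves $\Phi_1^N=\dots=\Phi^N_{q-1}=0$, and agrees with $w(z)$ modulo $z^N$. By \eqref{eq:Wprime}, the value of $\Phi_0^N$ at this point is $2\ii z\phi'(z)=O(z^N)$. Since $N$ is arbitrary, the claim follows.

Regard the $z_j$ as series in $z$, and put $T=z_1$. By the claim, the series $z_{j+1}\circ T^{-1}$ solve the same $q-1$ equations as the $z_j$, so they are equal to them. Hence $z_j=T^{\circ j}$ and $T^{\circ q}=\mathrm{id}$. The series $\chi=\frac1q\sum_{j=0}^{q-1}\zeta^{-j}T^{\circ j}=z+O(z^2)$ satisfies $\chi\circ T=\zeta\chi$. Therefore $X=\Gamma_+\circ\chi^{-1}$ satisfies \eqref{eq:formal}.
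\end{proof}

\subsection{The $\ell$-adic argument}\label{sub:adic}

Throughout this subsection, $f$ is a formal hyperbola with a periodic root of unity of each order $q\geq q_0$.

We first write \eqref{eq:formal} in coefficients. Let $\zeta$ be periodic of order $q$, and write
\[
X=z\sum_{n\geq0}b_nz^n,\qquad Y=z^{-1}\sum_{n\geq0}c_nz^n,\qquad b_0=c_0=1 .
\]
If $q\mid n$, a substitution $z\mapsto z+\lambda z^{n+1}$ preserves \eqref{eq:formal}. So we normalize $X$ by requiring $b_n=0$ for all positive multiples $n$ of $q$. The identity $XY=1+\sum a_nX^n$ gives
\begin{equation}\label{eq:curve}
b_n+c_n=a_n+\Theta_n .
\end{equation}
Here $a_1=a_2=0$, and $\Theta_n$ is a polynomial with integer coefficients in the $a_j,b_j,c_j$ with $0<j<n$. In each of its monomials the indices add up to $n$.

Put $[j]=(\zeta^j-\zeta^{-j})/(\zeta-\zeta^{-1})$. Equation \eqref{eq:formal} becomes
\begin{equation}\label{eq:bilinear}
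\sum_{i+j=n}e_{i,j}b_ic_j=0,\qquad e_{i,j}=(i+1)[j-1]-(j-1)[i+1].
\end{equation}
Since $e_{n,0}-e_{0,n}=\zeta^n+\zeta^{-n}-2$, we can write it as
\begin{equation}\label{eq:recursion}
\zeta^{-n}(\zeta^n-1)^2b_n+e_{0,n}(b_n+c_n)+\sum_{0<i<n}e_{i,n-i}b_ic_{n-i}=0 .
\end{equation}
The number $[j]$ is an integer polynomial in $\zeta+\zeta^{-1}$, and this polynomial takes the value $j$ at $2$. Hence
\begin{equation}\label{eq:divisible}
e_{i,j}\in(\zeta-1)^2\Z[\zeta].
\end{equation}
If $\zeta^n=1$ and $i+j=n$, then $[j-1]=-[i+1]$ and $e_{i,j}=-n[i+1]$. In this case \eqref{eq:recursion} says that the quantity
\[
V_n=b_n+c_n+\sum_{0<i<n}[i+1]b_ic_{n-i}
\]
vanishes.

Next we choose the prime. Cassels' embedding theorem \cite{C} states that, given a finitely generated extension of $\Q$ and finitely many of its nonzero elements, there are infinitely many primes $\ell$ for which the field embeds in $\Q_\ell$ with these elements mapped to units. Fix a prime $\ell>q_0$, as large as we please, and an embedding of $\Q(a_3,\dots,a_{q_0-1})$ in $\Q_\ell$ which maps $a_3,\dots,a_{q_0-1}$ into $\Z_\ell$.

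Let $\mathbb E\subset\C$ be obtained from this field by adjoining all roots of unity of order not divisible by $\ell^2$, and extend the embedding to $\mathbb E$. The image lies in the completion $\K$ of the maximal unramified extension of $\Q_\ell(\mu_\ell)$, where $\mu_\ell$ is the group of $\ell$-th roots of unity. The ring of integers $\cO$ of $\K$ is a complete discrete valuation ring, and we denote its maximal ideal by $\fm$. A complex number will be called \emph{integral} if it lies in $\mathbb E$ and is mapped into $\cO$. Recall that if $\ell\nmid d$, then a root of unity of order $d$ or $d\ell$ has order $d$ modulo $\fm$.

\begin{lemma}\label{lem:fintegral}
All the coefficients $a_n$ are integral.
\end{lemma}

\begin{proof}
Let $n\geq q_0$, and suppose that $a_j$ is integral for $j<n$. Take a periodic $\zeta$ of order $q$, where $q=n$ if $\ell\nmid n$, and $q=\ell$ otherwise. If $q\nmid j$, then $(\zeta^j-1)/(\zeta-1)$ is a unit of $\cO$: in the first case it is a quotient of units, and in the second it is a cyclotomic unit.

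We check by induction that $b_j,c_j$ are integral for $j<n$. Their sum is integral by \eqref{eq:curve}. If $q\mid j$, then $b_j=0$. Otherwise $b_j$ is integral by \eqref{eq:recursion} and \eqref{eq:divisible}. Finally $q\mid n$, so $V_n=0$. Thus $b_n+c_n$ is integral, and so is $a_n$, by \eqref{eq:curve}.
\end{proof}

Now let $\zeta$ be periodic of order $d\ell$, with $\ell\nmid d$. By \eqref{eq:curve} and \eqref{eq:recursion}, $X$ has coefficients in $\mathbb E$. They need not be integral, since $\zeta^n-1\in\fm$ when $d\mid n$. Consider instead the billiard map on the invariant curve,
\[
g(x)=X\big(\zeta X^{-1}(x)\big).
\]
The next lemma is the main point of the paper. If $g$ were not integral, its graph would be one branch of an irreducible curve with a second branch at $x=0$, belonging to another multiplier. The polygons on the two branches would have different areas, while the area is constant on the whole curve.

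\begin{lemma}\label{lem:gintegral}
If $\zeta$ is periodic of order $q=d\ell$, where $\ell\nmid d$ and $d\neq4$, then the coefficients of $g$ are integral.
\end{lemma}

\begin{proof}
By \eqref{eq:formal}, the series $x_j=g^{\circ j}(x)$ satisfy $x_{j+q}=x_j$ and
\begin{equation}\label{eq:flaw}
f(x_{j+1})-f(x_{j-1})=f'(x_j)(x_{j+1}-x_{j-1}).
\end{equation}
These equations say that $\sum_{j=0}^{q-1}\big(x_{j+1}f(x_j)-x_jf(x_{j+1})\big)$ is stationary in each vertex. So this sum has zero derivative in $x$, and equals its constant term $q(\zeta-\zeta^{-1})$.

Divide \eqref{eq:flaw} by $x_{j+1}-x_{j-1}\neq0$ and multiply by $x_{j-1}x_{j+1}$. The result is
\[
x_{j-1}x_{j+1}/x_j^2=1+H(x_{j-1},x_j,x_{j+1}),
\]
where $H$ is a power series without constant term. Its coefficients lie in $\cO$ by Lemma \ref{lem:fintegral}. We use it to iterate the billiard map on a general initial condition. In the ring $A=\cO[[x,s]]$, define
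\[
u_0=1,\qquad u_1=\zeta+s,\qquad u_{j+1}=u_j^2u_{j-1}^{-1}\big(1+H(xu_{j-1},xu_j,xu_{j+1})\big).
\]
The last equation determines $u_{j+1}$ order by order in $x$. Each $u_j$ is a unit, equal to $(\zeta+s)^j$ at $x=0$. Consider the following two elements of $A$:
\[
\Psi=u_q-1,\qquad U=\sum_{j=0}^{q-1}\big(xu_{j+1}f(xu_j)-xu_jf(xu_{j+1})\big)-q(\zeta-\zeta^{-1}).
\]
At $x=0$ they are
\begin{equation}\label{eq:atzero}
\Psi(0,s)=(\zeta+s)^q-1,\qquad U(0,s)=qs\Big(1+\frac1{\zeta(\zeta+s)}\Big).
\end{equation}
Since $\ell$ is odd and $d\neq4$, we have $1+\zeta^{-2}\notin\fm$. So the last bracket is a unit of $\cO[[s]]$.

Let $\sigma=g(x)/x-\zeta\in x\K[[x]]$. The substitution $s=\sigma$ is a homomorphism $A\to\K[[x]]$. By uniqueness it maps $u_j$ to $x_j/x$, and hence it maps $\Psi$ and $U$ to zero.

We now use Weierstrass preparation and division over the complete local ring $\cO[[x]]$, and unique factorization in $\cO[[x]]$ and $\cO[[s]]$; see \cite[Chapter VII, \S3]{B}. As $\Psi(0,s)$ is nonzero modulo $\fm$, the series $\Psi$ is a unit times a monic polynomial $\Psi_1\in\cO[[x]][s]$, and $U$ is congruent modulo $\Psi_1$ to a polynomial $U_1\in\cO[[x]][s]$. Both polynomials vanish at $\sigma$. Let $\Pi$ be the monic minimal polynomial of $\sigma$ over the fraction field of $\cO[[x]]$. By Gauss's lemma, $\Pi$ lies in $\cO[[x]][s]$ and divides $\Psi_1$ and $U_1$ there. Therefore $\Pi$ divides $U$ in $A$.

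By \eqref{eq:atzero}, $\Pi(0,s)$ divides $qs$ in $\cO[[s]]$. It is monic, so it is not divisible by a uniformizer of $\cO$. It vanishes at $s=0$, because $\sigma(0)=0$. Thus $\Pi(0,s)$ is $s$ times a unit, and $\partial_s\Pi(0,0)$ is a unit of $\cO$. Solving $\Pi(x,\sigma)=0$ order by order, we get $\sigma\in\cO[[x]]$.
\end{proof}

\begin{lemma}\label{lem:congruence}
Let $\zeta$ be periodic of order $d\ell$, where $d\geq3$ and $d\neq4$. Let $n$ be a multiple of $d$ with $\ell\nmid n$. Suppose that $b_j=0$ for all multiples $j$ of $d$ with $0<j<n$. Then $b_j,c_j$ are integral for $j<n$, and $V_n\in\fm$.
\end{lemma}

\begin{proof}
If $d\nmid j$, then $\zeta^j-1$ is a unit. So \eqref{eq:curve} and \eqref{eq:recursion} show by induction that $b_j,c_j$ are integral for $j<n$, and that $b_n+c_n$ is integral.

Compare the coefficients of $z^{n+1}$ in $X(\zeta z)=g(X(z))$. By Lemma \ref{lem:gintegral}, $(\zeta^n-1)b_n$ is integral. Since $\zeta^n-1\in\fm$, the first term of \eqref{eq:recursion} lies in $\fm$. Moreover $\zeta-\zeta^{-1}$ is a unit, so $e_{i,n-i}\equiv-n[i+1]$ modulo $\fm$. Hence $nV_n\in\fm$, and $n$ is a unit.
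\end{proof}

\subsection{Finishing the proof of Theorems \ref{thm:main} and \ref{thm:any}}\label{sub:finish}

Suppose that one of the theorems fails. Increasing $q_0$ weakens the assumptions, so we may take $q_0\geq4$. Let $f\neq x^{-1}$ be given by Lemma \ref{lem:limit}.

If $a_n\neq0$ for some $n$ not divisible by $4$, let $m$ be the least such $n$. Otherwise, let $m$ be the least $n$ with $a_n\neq0$. Replacing $f(x)$ by $\lambda f(\lambda x)$ preserves periodic roots, so we may assume that $a_m=1$. We apply Subsection \ref{sub:adic} with a prime $\ell>\max\{q_0,m\}$.

\medskip\noindent\emph{The case $m\neq4$.}
Take a periodic $\zeta$ of order $m\ell$. If $4\mid m$, then \eqref{eq:curve} and \eqref{eq:recursion} show by induction that $a_j=b_j=c_j=0$ for all $0<j<m$. If $4\nmid m$, they show the same for all $0<j<m$ not divisible by $4$. Either way, every monomial in these variables whose indices add up to $m$ vanishes. Hence $V_m=a_m=1$. This contradicts Lemma \ref{lem:congruence} with $d=n=m$.

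\medskip\noindent\emph{The case $m=4$.}
Now $a_j=0$ unless $4\mid j$. By the same induction, this holds for $b_j$ and $c_j$ too, for every periodic $\zeta$. In particular $b_6=0$, so Lemma \ref{lem:congruence} applies with $(d,n)=(8,8)$, $(12,12)$ and $(6,12)$. Equations \eqref{eq:curve} and \eqref{eq:bilinear} give
\begin{gather*}
b_4+c_4=1,\qquad b_8+c_8=a_8+4b_4-b_4c_4,\\
b_{12}+c_{12}=a_{12}+8a_8b_4+4b_8+6b_4^2-b_4c_8-b_8c_4,\\
([5]-5)b_4+([3]-3)c_4=0,\\
([9]-9)b_8+(5[3]-3[5])b_4c_4+([7]-7)c_8=0,
\end{gather*}
while
\[
V_8=b_8+c_8+[5]b_4c_4,\qquad V_{12}=b_{12}+c_{12}+[5]b_4c_8+[9]b_8c_4 .
\]
We solve these equations modulo $\fm$, where $2$ and $3$ are invertible. The residue of $\zeta^2+\zeta^{-2}$ is $0$, $1$, $-1$ for $d=8$, $12$, $6$, respectively, and it determines $[j]$ for odd $j$. The first row of the following table gives $a_8$, which is then used in the other two.
\[
\renewcommand{\arraystretch}{1.4}
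\begin{array}{c|cccc|cccc|l}
d&[3]&[5]&[7]&[9]&b_4&c_4&b_8&c_8&\\ \hline
8&1&-1&&&-\frac12&\frac32&&&V_8\equiv a_8-\frac12\\
12&2&1&-1&-2&-\frac13&\frac43&0&-\frac7{18}&V_{12}\equiv a_{12}-\frac23\\
6&0&-1&1&0&-1&2&1&-\frac52&V_{12}\equiv a_{12}-1
\end{array}
\]
By Lemma \ref{lem:congruence}, all three expressions in the last column lie in $\fm$. Subtracting the last two gives $\frac13\in\fm$, which is false. This contradiction proves both theorems. \qed

\end{document}
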